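# The dilute Bose gas with attraction and hard cores: universality of the energy to third order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two finite-range radial potentials with the same scattering length $a>0$ have ground state energy densities that differ by $O(\rho^3)$. The potentials may have hard cores, and attractive parts of any strength below the threshold for many-body binding. This proves the conjecture of Lieb and Yngvason on attractive potentials everywhere below that threshold, together with the Lee–Huang–Yang correction. It also gives the third-order upper bound for hard spheres.

## 1. Results

We set $\hbar^2/2m=1$. Let $v=v_+-v_-:\mathbb R^3\to(-\infty,\infty]$ be radial, measurable and bounded below, and put
$$H[v]=T+V[v],\qquad T=-\sum_{i=1}^N\Delta_i,\qquad V[v]=\sum_{i<j}v(x_i-x_j).$$
Let $e_v(\rho)$ be the bosonic ground state energy per unit volume in the thermodynamic limit, with Dirichlet conditions. The scattering length $a=a(v)$ is given by
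$$8\pi a=\inf\Big\{\int 2|\nabla f|^2+vf^2:\ f-1\in\dot H^1(\mathbb R^3)\Big\}.\tag{1.1}$$
We write $Y=\rho a^3$.

### Previously known results

For $v\ge0$, Dyson [1] and Lieb and Yngvason [2] proved that $e_v/(4\pi a\rho^2)\to1$. The lower bound in [2] has relative error $O(Y^{1/17})$.

The second-order (Lee–Huang–Yang) term is now known for all finite-range $v\geq0$. The upper bound is due to Yau and Yin [3], Basti, Cenatiempo and Schlein [4], and, with hard cores, Basti, Brooks, Cenatiempo, Olgiati and Schlein [5]. The lower bound is due to Fournais and Solovej [6]. For hard spheres it states that, for some $\eta>0$,
$$e_v(\rho)\ge4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}Y^{1/2}-CY^{1/2+\eta}\Big).\tag{1.2}$$
Brooks, Oldenburg, Saint Aubin and Schlein [7, Theorem 1] proved an upper bound containing Wu's third-order term. For small $Y$,
$$e_v(\rho)\le4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}Y^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)Y\log Y+CY\Big).\tag{1.3}$$
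They assume that $v\in L^2$ is radial, compactly supported and stable, with $a>0$ and no two-body bound state. For hard cores, the best upper bound [5] has relative error $O(Y^{1/2+\delta})$ with a small $\delta$.

Lieb and Yngvason [2] conjectured that their formula holds whenever $a>0$ and there is no $N$-body bound state for any $N$. The lower bound was known only for sufficiently shallow or narrow negative parts, and only to leading order (Lee [8], Yin [9]). The problem is described as open in [10].

### New results

Call $v$ **subcritical** if there is $\delta>0$ such that
$$H[v_+-(1+\delta)v_-]\ge0\quad\text{on }L^2(\mathbb R^{3N})\text{ for every }N.$$
Call $v$ **admissible** if it is subcritical, $a(v)>0$, and one of the following holds:

- (a) $v\ge0$.
- (b) For some $r_c\ge0$, $v=\infty$ on $|x|<r_c$ and $v$ is bounded on $|x|>r_c$. This includes all bounded $v$.
- (c) $v$ is bounded outside every neighbourhood of $0$, and $|x|^3v(x)\to\infty$ as $x\to0$.

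**Theorem 1.** Let $v,w$ be admissible, of finite range, with $a(v)=a(w)$. There is $C=C(v,w)$ such that for all small $\rho$,
$$|e_v(\rho)-e_w(\rho)|\le C\rho^3 .$$

Taking for $w$ the hard-sphere potential, and then a bounded nonnegative potential, gives the following.

**Corollary 2.** Both (1.2) and (1.3) hold, for small $\rho$, for every admissible $v$ of finite range. In particular, the Lee–Huang–Yang formula holds for all these potentials, and (1.3) holds for hard spheres.

We can also treat infinite range, including subcritical Lennard-Jones potentials.

**Theorem 3.** Let $v$ be admissible, with $v\ge c>0$ near $0$ and $|v(x)|\le C|x|^{-3-\varepsilon}$ for large $|x|$, where $\varepsilon>0$. Then $e_v(\rho)/(4\pi a\rho^2)\to1$ as $\rho\to0$.

Subcriticality is sharp up to an endpoint. In a family $v_+-\lambda v_-$, the couplings $\lambda\geq0$ without bound states form an interval $[0,\lambda_c]$, and every $\lambda<\lambda_c$ is subcritical. For $\lambda>\lambda_c$, a gas of separated bound clusters has negative energy, so the formula fails.

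We do not decide the single value $\lambda=\lambda_c$. Nor do we prove the lower bound matching (1.3), although Theorem 1 reduces it to one potential of one's choice. The $\rho^3$ term is expected to depend on more than $a$ (see [7]), so the exponent in Theorem 1 should be optimal.

### Method

We deform the potential at fixed $a$. By the Hellmann–Feynman formula, the energy changes by $\frac12\int\dot v\,\varrho$ per unit volume, where $\varrho$ is the pair density. We show that, at short distances and after averaging over angles, $\varrho=\text{const}\cdot f^2+O(\rho^3)$, where $f$ minimizes (1.1). The main term drops out because $\int\dot vf^2=8\pi\dot a=0$.

This factorization is a rigorous form of the "contact" relation of the physics literature [11]. We also use IMS localization, Agmon's weight method, and the Hoffmann-Ostenhofs' observation that square roots of densities are subsolutions [12]. The bounds (1.2) and (1.3) are not used in the proof of Theorem 1.

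## 2. Local coercivity

Operator inequalities are meant as forms, and all functions are real. The bosonic and unrestricted ground state energies coincide, so energy lower bounds apply to non-symmetric functions. We write $B_r=B(0,r)$.

In Sections 2–4 we fix a bounded admissible $v_*$ supported in $\overline B_1$, and let $v$ be **any bounded radial potential with $v\ge v_*$ supported in $\overline B_1$**. Constants depend only on $v_*$ and on the indices $k,m$ below. In particular, they do not depend on $\|v\|_\infty$. The chemical potential $\mu>0$ is small in terms of these data, and $\xi=\mu^{-1/2}$.

We allow an external potential $-U$, where $U=0$ or $U=\kappa s_0^{-2}1_{B(z_0,s_0)}$ with arbitrary $z_0$ and $s_0\ge1$. Subcriticality gives $H[v]\ge\delta V[v_-]$ and $H[v]\ge\frac\delta{1+\delta}H[v_+]$. Hardy's inequality gives $U\le-4\kappa\Delta$. We can therefore fix $\kappa,c_0>0$ such that
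$$H[v]-\sum_iU(x_i)\ge c_0\big(T+V[|v|]\big)\quad\text{on }\mathbb R^{3N}\text{ for all }N.\tag{2.1}$$

For $D\subset\mathbb R^3$, let $n_D$ be the number of particles in $D$, and define the form
$$\mathcal E_D(\psi)=\int\sum_{i:\,x_i\in D}|\nabla_i\psi|^2+\sum_{i<j:\ x_i,x_j\in D}|v(x_i-x_j)|\psi^2 .$$

**Lemma 2.1.** For a cube $Q$ of side $\ell\ge2$, we have $\mathcal E_Q\ge c\,n_Q\min\{(n_Q-1)\ell^{-3},1\}$.

*Proof.* For $y\in Q$, the bounded function $q=(v_*)_+(\cdot-y)$ satisfies $\int_Qq\ge\frac18\int(v_*)_+>0$. Let $\psi_Q$ be the mean of a one-particle function $\psi$ on $Q$. The inequality $\|\psi-\psi_Q\|_{L^6(Q)}\le C\|\nabla\psi\|_{L^2(Q)}$ bounds first $\psi_Q^2$, and then $\ell^{-3}\int_Q\psi^2$, by $C\int_Q(|\nabla\psi|^2+q\psi^2)$.

Grouping the particles in $Q$ into pairs now gives $\mathcal E_Q\ge c\ell^{-3}(n_Q-1)$. On the set $n_Q=n\ge2$, apply this to $j^3$ equal subcubes, with $j=\lfloor\min\{(n/2)^{1/3},\ell/2\}\rfloor$. The result is $\mathcal E_Q\ge c(j/\ell)^3(n-j^3)$, which proves the claim. ∎

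Let $\Lambda$ be a cube of side $L\geq2$ with Dirichlet conditions. On the Fock space over $\Lambda$, define
$$\Omega=\inf\operatorname{spec}\Big(H[v]-\sum_iU(x_i)-\mu N\Big),\qquad K=H[v]-\sum_iU(x_i)-\mu N-\Omega .$$
Thus $K\ge0$ **for every particle number**. Since $\Omega\le0$, (2.1) and Lemma 2.1 show that the infimum is attained, at some $N\le1+C\mu L^3$. Let $\Psi$ be a normalized $N$-particle state with $K\Psi=0$, and let $\langle\cdot\rangle$ and $\mathbb P$ refer to $\Psi^2$.

**Lemma 2.2.** For every $z\in\mathbb R^3$,
$$K\ge c\sum_{i:\,|x_i-z|<\xi}|x_i-z|^{-2}-C/\xi .$$

*Proof.* Choose $\chi^2+\tilde\chi^2=1$ with $\chi=1$ on $B(z,r)$, $\chi=0$ outside $B(z,r+b)$, and $|\nabla\chi|^2+|\nabla\tilde\chi|^2\le Cb^{-2}$. Apply the IMS formula to the functions
$$\psi_I=\psi\prod_{i\in I}\chi(x_i)\prod_{i\notin I}\tilde\chi(x_i),$$
where $I$ runs over all sets of particle labels. Use (2.1) for the particles in $I$, and $K\ge0$ for the others.

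Put $m_{ij}=\max(|x_i-z|,|x_j-z|)$. An interacting pair can be split between the two groups only if $r<m_{ij}<r+b+1$. Hence
$$K\ge c_0\mathcal E_{B(z,r)}-\sum_{i<j}1_{\{r<m_{ij}<r+b+1\}}v_-(x_i-x_j)-(\mu+Cb^{-2})\,n_{B(z,r+b)}.$$
Average over $r>0$ with density $\xi^{-1}e^{-r/\xi}$. A pair gets weight $e^{-m_{ij}/\xi}$ in $\mathcal E_{B(z,r)}$, and weight at most $(e^{(b+1)/\xi}-1)e^{-m_{ij}/\xi}$ in the second term. Take $b$ to be a small fixed multiple of $\xi$. Then half of the first term absorbs the second.

Tile space by cubes $Q$ of side $2\xi$, one of which, $Q_0$, is centred at $z$. We have shown that
$$K\ge\sum_Qe^{-\operatorname{dist}(z,Q)/\xi}\,(c\,\mathcal E_Q-C\mu n_Q).$$
Hardy's inequality on a cube gives $\sum_{x_i\in Q_0}|x_i-z|^{-2}\le C(\mathcal E_{Q_0}+\mu n_{Q_0})$. For any fixed $c',C'>0$, Lemma 2.1 gives $c'\mathcal E_Q-C'\mu n_Q\ge-C/\xi$, because only $n_Q\le C\xi$ can give a negative value. Summing over $Q$ finishes the proof. ∎

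## 3. Bounds on correlation functions

For $x=(x_1,\dots,x_k)$, set
$$\phi_k(x)=\sqrt{\tfrac{N!}{(N-k)!}}\ \Psi(x,\cdot)\in L^2(\Lambda^{N-k}),\qquad\rho_k(x)=\|\phi_k(x)\|^2 .$$
These are zero outside $\Lambda^k$, and zero if $k>N$. For $F\ge0$ on $\mathbb R^{3k}$, let $[F]_r$ be the supremum of the averages of $F$ over axis-parallel cubes of side $r$. Put $M_k=[\rho_k]_1<\infty$.

**Lemma 3.1.** Let $Z$ be a set of at most $m$ points, let $0<r\le s\le\xi$, and let $n$ count the particles within distance $r$ of $Z$. Then
$$\langle(s/r)^{\gamma n}\rangle\le\exp(1+Cms^2/\xi),\qquad\gamma=c_1m^{-1/2},$$
where $c_1\in(0,1]$ and $C$ do not depend on $m$.

*Proof.* Let $d_i=\operatorname{dist}(x_i,Z)$, and define
$$F=\frac\gamma2\sum_i\log_+\frac s{\max(d_i,r)},\qquad\Gamma=\sum_{d_i<s}\frac{s^2}{d_i^2}.$$
Then $2F\le\Gamma$ and $s^2|\nabla F|^2\le\gamma^2\Gamma/4$. Averaging Lemma 2.2 over $z\in Z$ gives $s^2K\ge c\Gamma/m-Cs^2/\xi$.

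Since $K\Psi=0$, we have $(e^F\Psi,Ke^F\Psi)=\langle|\nabla F|^2e^{2F}\rangle$. For small $c_1$ it follows that $\langle e^{2F}(\Gamma-y)\rangle\le0$, where $y=Cms^2/\xi$. Therefore
$$\langle e^{2F}\rangle\le\langle e^{2F}(y+1-\Gamma)\rangle\le(y+1)e^{y+1}.\qquad∎$$

We need two consequences. First, let $1\le r\le\xi$, and let $Q$ be a cube of side at most $3r$. Cover $Q$ by boundedly many balls of radius $r/2$, and use the lemma with $m=1$ and $s=r$. This gives
$$\mathbb P(n_Q>t)\le Ce^{Cr^2/\xi-ct},\qquad\langle n_Q^k\rangle\le Cr^k.\tag{3.1}$$

Second, let $Z$ be the set of centres of $m$ unit cubes, and take $r=1$, $s=\sqrt\xi$. With $q=s^\gamma\geq 2$ we have $n^m1_{\{n\ge m\}}\le C_mq^{n-m}$. Hence
$$M_m\le C_m\,\xi^{-c_1\sqrt m/2}.\tag{3.2}$$

The attraction exerted on the first $k$ particles by the others is measured by
$$g_k(x)=\sum_{i\le k}\int v_-(x_i-y)\rho_{k+1}(x,y)\,dy .$$
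Clearly $[g_k]_r\le CM_{k+1}$ for $r\ge1$. In the rest of this section, sums over scales run over $1,2,4,\dots$.

**Lemma 3.2.** For $1\le r\le\xi$, and for dyadic $1\le\ell\le\xi$,
$$[\|\nabla\phi_k\|^2]_r\le C\big(r^{-2}[\rho_k]_r+[g_k]_r\big),\tag{3.3}$$
$$M_k\le C\Big([\rho_k]_\ell+\sum_{r\le\ell}r^2[g_k]_r\Big).\tag{3.4}$$

*Proof.* In $\Lambda^k$, the equation $K\Psi=0$ reads
$$\Big(H_k-\sum_{i\le k}U(x_i)-k\mu+W+K\Big)\phi_k=0.\tag{3.5}$$
Here $H_k$ is $H[v]$ for the first $k$ particles, $K\ge0$ acts on the others, and $W$ is the interaction between the two groups. We have $(\phi_k,W\phi_k)\ge-g_k$. Put
$$u=\|\phi_k\|,\qquad P=\sum_{i<j\le k}v_-(x_i-x_j)+\sum_{i\le k}U(x_i).$$
Test (3.5) with $\chi^2\phi_k$, where $\chi(x)$ is a cutoff at scale $r$, and apply (2.1) and Hardy's inequality to $\chi\phi_k$. Since $\mu\le r^{-2}$, we get
$$[\|\nabla\phi_k\|^2+Pu^2]_r\le C\big(r^{-2}[\rho_k]_r+[g_k]_r\big).\tag{3.6}$$
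This contains (3.3).

For (3.4) we may assume $\rho_k\ne0$. Let $\lambda^2$ be the bracket in (3.4), and put $\alpha_r=[\rho_k]_r^{1/2}+\lambda$. By (3.6), $r^2[|\nabla u|^2+Pu^2]_r\le C\alpha_r^2$ for dyadic $r\le\ell$. Compactness of $H^1\subset L^2$ on a cube and scaling give, for every $\varepsilon>0$,
$$[u^2]_r\le\varepsilon r^2[|\nabla u|^2]_r+C_\varepsilon[u]_r^2 .$$
Consequently
$$\alpha_r\le C([u]_r+\lambda).\tag{3.7}$$

Next let $u_\lambda=(u^2+\lambda^2)^{1/2}$, and test (3.5) with $\chi\phi_k/u_\lambda$ for smooth $\chi\ge0$. Since $|\nabla u_\lambda|\le\|\nabla\phi_k\|$, we obtain Kato's inequality
$$-\Delta u_\lambda\le F:=(P+k\mu)u+g_k/\lambda .$$
It holds in all of $\mathbb R^{3k}$, because the test function satisfies the Dirichlet condition for every $\chi$. Thus, for $2r\le\ell$,
$$e^{4r^2\Delta}u_\lambda\le e^{\ell^2\Delta}u_\lambda+\int_{4r^2}^{\ell^2}e^{t\Delta}F\,dt.$$
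For nonnegative functions, $\|e^{t\Delta}\,\cdot\,\|_\infty$ is comparable to $[\,\cdot\,]_s$ when $t\asymp s^2$. Therefore
$$[u]_r\le C\Big(\lambda+\sum_{2r\le s\le\ell}s^2[F]_s\Big).$$
The terms containing $g_k/\lambda$ add up to at most $\lambda$. Also $[Pu]_s\le[P]_s^{1/2}[Pu^2]_s^{1/2}$. With (3.7), this gives
$$\alpha_r\le C\lambda+C\sum_{2r\le s\le\ell}\varepsilon_s\alpha_s,\qquad\varepsilon_s=s[P]_s^{1/2}+\mu s^2 .$$
Finally,
$$s[P]_s^{1/2}\le Cs^{-1/2}+C\min\{s/s_0,(s_0/s)^{1/2}\},$$
where the last term is absent if $U=0$. So $\sum_{s\le\xi}\varepsilon_s\le C$. The discrete Gronwall inequality, started from $\alpha_\ell\le2\lambda$, gives $\alpha_1\le C\lambda$. ∎

**Proposition 3.3.** For each fixed $k$, we have $M_k\le C\mu^k$, and $[\|\nabla\phi_k\|^2]_r\le Cr^{-2}\mu^k$ for $1\le r\le\xi$.

*Proof.* Let $k\ge2$, and let $Q_1,\dots,Q_k$ be cubes of side $r\in[1,\xi]$. Then $\int_{Q_1\times\dots\times Q_k}g_k\le C\sum_i\langle X_i\rangle$. Here $X_i$ counts the $(k+1)$-tuples of distinct particles whose $l$-th member lies in $Q_l$ for $l\leq k$, and whose last member is within distance $1$ of the $i$-th.

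Choose $j\ne i$ with $j\le k$. Then $X_i\le n_{Q_j}X'$, where $X'$ counts the $k$-tuples of the same kind with the $j$-th member omitted. We have $\langle X'\rangle\le Cr^{3(k-1)}M_k$, and
$$\langle X_i\rangle\le t\langle X'\rangle+\langle X_i^2\rangle^{1/2}\,\mathbb P(n_{Q_j}>t)^{1/2}.$$
Take $t=C'r^2/\xi+\sqrt r$ with $C'$ large. By (3.1) and Hölder's inequality,
$$r^2[g_k]_r\le C(r/\xi+r^{-1/2})M_k+Ce^{-c\sqrt r}.$$

Insert this in (3.4) for $r\ge(\log\xi)^4$, and use $[g_k]_r\le CM_{k+1}$ for smaller $r$. Choose $\ell\asymp\xi$ with $\ell/\xi$ so small that the terms containing $M_k$ can be absorbed. By (3.1), $[\rho_k]_\ell\le C\ell^{-2k}\le C\mu^k$. Hence
$$M_k\le C\mu^k+C(\log\xi)^8M_{k+1}\qquad(k\ge2).$$
Iterate up to a fixed $m>k$ with $c_1\sqrt m/2>2k$, and apply (3.2). This gives $M_k\le C\mu^k$.

For $k=1$, (3.4) with $\ell\asymp\xi$ gives $M_1\le C\mu+C\xi^2M_2\le C\mu$. The gradient bound follows from (3.3). ∎

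The external potential was introduced for the following consequence, which holds for all states.

**Corollary 3.4.** If $U=0$, then $n_{B(z,s)}\le C(s^2K+\mu s^3)$ for all $z$ and all $s\ge1$.

*Proof.* Let $\Omega'$ and $\Psi'$ correspond to $U=\kappa s^{-2}1_{B(z,s)}$. By Proposition 3.3, applied to $\Psi'$,
$$K-\kappa s^{-2}n_{B(z,s)}\ge\Omega'-\Omega\ge-\kappa s^{-2}(\Psi',n_{B(z,s)}\Psi')\ge-C\mu s.\qquad∎$$

## 4. The pair density at short distances

From now on $U=0$. Use the coordinates $x_{1,2}=X\pm x/2$, and define
$$\varrho(x)=L^{-3}\int\rho_2(X+x/2,X-x/2)\,dX,\qquad\text{so that}\qquad\langle V[q]\rangle=\frac{L^3}2\int q\varrho .$$
A bar denotes the average over the directions of $x$.

Let $h=-2\Delta+v$. By (2.1) for two particles, $h\ge-2c_0\Delta$. The minimizer $f$ of (1.1) is radial, solves $hf=0$, and equals $1-a/|x|$ for $|x|\ge1$, with $0<a\le1$.

Let $G$ be the inverse of $h$ on the *radial* functions in $L^2(B_2)$, with Dirichlet conditions. The radial Dirichlet eigenvalues of $-\Delta$ on $B_2$ are $(\pi n/2)^2$, so $\operatorname{Tr}G\le C$.

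**Proposition 4.1.** If $L\ge\xi^5$, there is a number $\mathcal C\geq0$ such that $\mathcal R=\overline\varrho-\mathcal Cf^2$ satisfies
$$\|\mathcal R\|_{W^{1,1}(B_1)}\le C\mu^3,\qquad\int q|\mathcal R|\le C\mu^3\operatorname{Tr}(GqG)$$
for all bounded radial $q\ge0$ supported in $\overline B_1$.

*Proof.* We may assume $N\ge2$. Regard $\phi=L^{-3/2}\phi_2$ as a function of $x$ with values in $\mathfrak H=L^2(\mathbb R^3_X\times\Lambda^{N-2})$. Then $\varrho(x)=\|\phi(x)\|^2$, and (3.5) becomes
$$(h+A+W)\phi=3\mu\phi\quad(x_1,x_2\in\Lambda),\qquad A=-\tfrac12\Delta_X+K+\mu\ge\mu .$$
The operator $A$ acts in $\mathfrak H$ and does not depend on $x$.

**Step 1: isolating the pair.** Fix a radial $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Let $1_\partial$ be the indicator of $\operatorname{dist}(X,\Lambda^c)\le3\xi$. Choose a smooth $\zeta_\partial(X)$, with uniformly bounded first and second derivatives, such that $0\le\zeta_\partial\le1_\partial$ and $\zeta_\partial=1$ where $\operatorname{dist}(X,\Lambda^c)\le2\xi$.

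Fix a smooth $\theta$ with $\theta(0)=0$ and $\theta=\pi/2$ on $[1,\infty)$, and set
$$\vartheta=\theta\Big(\zeta_\partial(X)+\sum_{j\ge3}\big(\zeta(x_1-x_j)+\zeta(x_2-x_j)\big)\Big),$$
$$\varphi=\zeta(x/\xi)\cos\vartheta\ \phi,\qquad\tilde\varphi=\zeta(x)\sin\vartheta\ \phi .$$
On $B_1$ we have $\varrho=\|\varphi\|^2+\|\tilde\varphi\|^2$. On the support of $\varphi$, we have $W=0$ and $x_1,x_2$ stay away from $\partial\Lambda$. Commuting the cutoffs with the Laplacians gives
$$(h+A)\varphi=S\quad\text{in }L^2(\mathbb R^3;\mathfrak H),\qquad(h+A+W_+)\tilde\varphi=\tilde S\quad\text{weakly in }\Lambda^N,$$
with sources that we now estimate.

Call $j\ge3$ *near* if $x_j$ is within distance $2$ of $x_1$ or $x_2$, and let $\nu$ be the number of near particles. Since $W_-\le C\nu$, the product rule gives $|S|+|\tilde S|\le C(\Sigma_1+\Sigma_2)$ pointwise, where
$$\Sigma_1=\nu^2|\phi|+\nu|\nabla_{1,2}\phi|+\sum_{j\text{ near}}|\nabla_j\phi|,$$
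$$\Sigma_2=\mu|\phi|+\xi^{-1}1_{\{|x|\ge\xi\}}|\nabla_{1,2}\phi|+1_\partial\big(|\phi|+|\nabla_{1,2}\phi|\big).$$
For $1\le r\le4\xi$, Proposition 3.3 yields
$$\int_{B_r}\|\Sigma_1\|^2\le C\mu^3r^3,\qquad\int_{B_r}\|\Sigma_2\|^2\le C\mu^4r^3.\tag{4.1}$$
For the first bound, apply Cauchy–Schwarz to the sum over $j$ and expand the powers of $\nu$ in falling factorials. Each resulting term is at most $CL^{-3}$ times an integral of $\rho_k$ or $\|\nabla\phi_k\|^2$, with $3\le k\le6$, over $O(L^3r^3)$ unit cubes. For the second bound, use the gradient estimate at scale $\xi$ in the middle term. The boundary term contributes at most $C\mu^2r^3\xi/L\le C\mu^4r^3$.

Let $\Pi(x)$ be multiplication by $1_{\{\nu\ge1\}}$ in $\mathfrak H$, so that $\Sigma_1=\Pi\Sigma_1$. Corollary 3.4, applied for each $X$, gives
$$\int_{B_r}\Pi(x)\,dx\le Cn_{B(X,r+2)}\le C(r^2A+\mu r^3),\qquad\Pi(x)\le CA\quad(|x|\le2).$$
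With (4.1), Cauchy–Schwarz and $A\ge\mu$, we conclude that
$$\int_{B_r}|(\psi,S(x))|\,dx\le C\mu^{3/2}r^3\big(\psi,(A/r+\mu)\psi\big)^{1/2}\qquad(\psi\in\mathfrak H),\tag{4.2}$$
$$\|S\|_{L^2(B_4)}+\|A^{-1/2}S\|_{L^2(B_2)}+\|\tilde S\|_{L^2(B_2)}\le C\mu^{3/2}.\tag{4.3}$$

**Step 2: regularity of $\varphi$.** Write $P^\perp\varphi=\varphi-\overline\varphi$. We claim that
$$\|A^{1/2}\varphi\|_{L^2(B_2)}+\|A\varphi\|_{L^2(B_2)}+\|P^\perp\varphi\|_{H^1(B_2)}\le C\mu^{3/2}.\tag{4.4}$$
Split $S=S_{\rm in}+S_{\rm out}$, where $S_{\rm in}=1_{B_4}S$.

Let $\varphi_{\rm in}=(h+A)^{-1}S_{\rm in}$. Testing its equation with $\varphi_{\rm in}$ and using Hardy's inequality gives $\|\nabla\varphi_{\rm in}\|_2+\|A^{1/2}\varphi_{\rm in}\|_2\le C\|S_{\rm in}\|_2$. Also $\|A\varphi_{\rm in}\|_2\le\|S_{\rm in}\|_2$, since $h\ge0$ commutes with $A$. So $\varphi_{\rm in}$ satisfies (4.4).

For the outer part, consider first the free solution
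$$\varphi_0(x)=(-2\Delta+A)^{-1}S_{\rm out}(x)=\int_0^\infty\!dt\int p_t(x-y)\,e^{-tA}S_{\rm out}(y)\,dy,$$
where $p_t$ is the kernel of $e^{2t\Delta}$. Let $|x|\le2$ and $r\le|y|<2r$, with $4\le r\le2\xi$. Then
$$p_t(x-y)+\sqrt t\,|\nabla p_t(x-y)|\le Ct^{-3/2}e^{-cr^2/t}.$$
For a unit vector $\psi$ and $\sigma\in\{0,\frac12,1\}$, the vector $\psi_t=A^\sigma e^{-tA}\psi$ satisfies
$$\big(\psi_t,(A/r+\mu)\psi_t\big)^{1/2}\le Ct^{-\sigma}\big((tr)^{-1/2}+\mu^{1/2}\big).$$
By (4.2), this annulus therefore contributes to each of $\|\nabla\varphi_0(x)\|$, $\|A^{1/2}\varphi_0(x)\|$ and $\|A\varphi_0(x)\|$ at most
$$C\mu^{3/2}r^3\int_0^\infty t^{-2}e^{-cr^2/t}\big((tr)^{-1/2}+\mu^{1/2}\big)\,dt\le C\mu^{3/2}\big(r^{-1/2}+r/\xi\big).$$
Since $S$ is supported in $B_{2\xi}$, summing over dyadic $r$ bounds all three quantities by $C\mu^{3/2}$ on $B_2$. By Poincaré's inequality, $\varphi_0$ satisfies (4.4).

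Because $(1-\zeta)v=0$, we have $(h+A)^{-1}S_{\rm out}=(1-\zeta)\varphi_0+\varphi_1$, where
$$(h+A)\varphi_1=-4\operatorname{div}(\varphi_0\nabla\zeta)+2\varphi_0\Delta\zeta .$$
Each $D\in\{A^{1/2},A,P^\perp\}$ commutes with $h$, $\Delta$, $A$ and $\zeta$. Apply $D$ and test with $D\varphi_1$, first with a spectral cutoff on $A$. Hardy's inequality gives
$$\|D\varphi_1\|_{H^1(B_2)}\le C\|\nabla D\varphi_1\|_2\le C\|D\varphi_0\|_{L^2(B_2)}.$$
This proves (4.4).

**Step 3: the radial part.** On $B_2$ we have $h\overline\varphi=J$, where $J=\overline S-A\overline\varphi$. The function $\overline\varphi-GJ$ is a radial solution of the homogeneous equation. Hence
$$\overline\varphi=f\varphi_*+GJ\qquad\text{for some }\varphi_*\in\mathfrak H .$$
Let $\hat A=\min(A,1)$. By (4.3) and (4.4),
$$\|J\|_{L^2(B_2)}\le\|\hat A^{-1/2}J\|_{L^2(B_2)}\le C\mu^{3/2}.$$
Since $\|f\|_{L^2(B_2)}\ge c$, we also have
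$$\|\hat A^{1/2}\varphi_*\|\le C\big(\|A^{1/2}\overline\varphi\|_{L^2(B_2)}+\|GJ\|_{L^2(B_2)}\big)\le C\mu^{3/2}.$$
Thus the scalar function $j(x)=(\varphi_*,J(x))$ satisfies $\|j\|_{L^2(B_2)}\le C\mu^3$. With $\mathcal C=\|\varphi_*\|^2$, we get on $B_1$
$$\mathcal R=2(\zeta f)(Gj)+\|GJ\|^2+\overline{\|\zeta P^\perp\varphi\|^2}+\overline{\|\tilde\varphi\|^2}.\tag{4.5}$$

**Step 4: the remainder.** Say that a radial $u\in H_0^1(B_2)$ has *size $\varepsilon$* if $\|u\|_{H^1}\le\varepsilon$ and $|u|\le G\omega$ for some radial $\omega$ with $\|\omega\|_2\le\varepsilon$. If $u_1,u_2$ have sizes $\varepsilon_1,\varepsilon_2$, then
$$\|u_1u_2\|_{W^{1,1}}\le C\varepsilon_1\varepsilon_2,\qquad\int q|u_1u_2|\le\varepsilon_1\varepsilon_2\|q^{1/2}G\|^2\le\varepsilon_1\varepsilon_2\operatorname{Tr}(GqG).\tag{4.6}$$

Suppose that $\Phi\in H_0^1(B_2;\mathfrak H)$ solves $(h+\mathcal B(x))\Phi=F$, where $\mathcal B(x)\ge0$ acts in $\mathfrak H$. Then $u=(\overline{\|\Phi\|^2})^{1/2}$ has size $C\|F\|_2$. Indeed, testing with $\Phi$ gives the $H^1$ bound. Next test with $\chi\Phi/(u^2+\lambda^2)^{1/2}$, for radial $\chi\ge0$, and let $\lambda\to0$. This gives $hu\le\omega:=(\overline{\|F\|^2})^{1/2}$. Testing this inequality with $(u-G\omega)_+$ shows that $u\le G\omega$.

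The equation for $\Phi$ was tested only with multiples of $\Phi$, so the argument also applies to $\tilde\varphi$. For $\Phi=\zeta P^\perp\varphi$ the source is $\zeta P^\perp S-2[\Delta,\zeta]P^\perp\varphi$, which (4.3) and (4.4) control. For $\Phi=\zeta f$ it is the bounded function $-2[\Delta,\zeta]f$.

Thus $\zeta f$ has size $C$, $Gj$ has size $C\mu^3$, and the last three terms of (4.5) are squares of functions of size $C\mu^{3/2}$. Now apply (4.6). ∎

## 5. Truncating the core

**Lemma 5.1.** If $v$ is admissible and of finite range, then $v^M=\min(v,M)$ is admissible for large $M$, and $a(v^M)\uparrow a(v)$.

*Proof.* It suffices to prove subcriticality. The minimizers of (1.1) for $v^M$ are then bounded in $1+\dot H^1$, and weak compactness and monotone convergence give $a(v^M)\uparrow a(v)$. Only case (c), and case (b) with $r_c>0$, need an argument.

Put $D=H[(v^M)_+]$, and let $d_i$ be the distance from $x_i$ to its nearest neighbour. We first construct a Lipschitz function $\theta:[0,\infty)\to[0,\pi/2]$, equal to $\pi/2$ on an interval $[0,r_M]$ outside which $v^M=v$, such that
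$$\sum_i\big(\theta'(d_i)^2+1_{\{\theta(d_i)\ne0\}}\big)\le o(1)\,D\qquad(M\to\infty),\tag{5.1}$$
uniformly in $N$.

In case (c), let $r_M=\varepsilon\to0$ so slowly that $v\le M$ for $|x|\ge\varepsilon$. Let $\theta$ decrease linearly to $0$ on $[\varepsilon,2\varepsilon]$. For large $M$ we have $v^M\ge\varepsilon^{-3}$ on $B_{2\varepsilon}$, which gives (5.1).

In case (b), let $r_M=r_c$ and $\varepsilon=M^{-1/2}$. Apply the one-dimensional Hardy inequality to $u(t)\min\{1,(t-r_c+\varepsilon)/\varepsilon\}$. For $r>r_c$ this gives
$$\int_{r_c}^r\frac{u^2\,dt}{(t-r_c+\varepsilon)^2}\le C\int_{r_c-\varepsilon}^r\big(u'^2+M1_{\{t<r_c\}}u^2\big)dt .$$
As in Dyson's argument [1, 2], use this in the variable $x_i$, along rays in the Voronoi cells of the other particles. The Jacobian $t^2$ is comparable to $1$ on $[r_c/2,2r_c]$, so
$$\sum_i\frac{1_{\{d_i<2r_c\}}}{((d_i-r_c)_++\varepsilon)^2}\le CD .$$
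Let $\theta$ decrease to $0$ on $[r_c,r_c+\sqrt\varepsilon]$, linearly in $\log(t-r_c+\varepsilon)$. Then (5.1) holds with $o(1)=C|\log\varepsilon|^{-2}$.

Next, for every $\eta>0$ there is $n_0$ such that, for large $M$,
$$\sum_{Q:\,n_Q>n_0}n_Q^2\le\eta D,\tag{5.2}$$
where $Q$ runs over a tiling by unit cubes. To see this, divide $Q$ into $j^3$ subcubes and take $n_0=2j^3$. At least $n_Q^2/(4j^3)$ pairs share a subcube. If first $j$ and then $M$ are large, each such pair has $v^M\ge4j^3/\eta$.

Now apply the IMS formula with the partition of unity
$$\chi_I=\prod_{i\in I}\cos\theta(d_i)\prod_{i\notin I}\sin\theta(d_i).$$
The localization error is $2\sum_i\theta'(d_i)^2$. Among the particles in $I$ we have $v^M=v$, so subcriticality of $v$ applies to them.

Every other pair contains a particle with $\theta(d_i)\ne0$. The number of such pairs within the range of $v$ is at most
$$Cn_0\sum_i1_{\{\theta(d_i)\ne0\}}+C\sum_{n_Q>n_0}n_Q^2 .$$
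Since $v_-$ is bounded, (5.1) and (5.2) give
$$D-(1+\delta)V[v_-]\ge-(C\eta+o(1))D .$$
Choose $\eta$ small and then $M$ large, so that $C\eta+o(1)\le\delta/2$. Then $v^M$ is subcritical. ∎

## 6. Proof of Theorem 1

Write $\Omega[v]=\Omega(v,\mu,L)$, with $U=0$. The dilated potential $v^{(\lambda)}(x)=\lambda^2v(\lambda x)$ has scattering length $a(v)/\lambda$, and
$$\Omega(v^{(\lambda)},\lambda^2\mu,L/\lambda)=\lambda^2\Omega(v,\mu,L).$$
Write $v\sim w$ if, after both are dilated to the same scattering length,
$$|\Omega[v]-\Omega[w]|\le C\mu^3L^3\qquad\text{for all small }\mu\text{ and all }L\ge L(\mu).$$
This is an equivalence relation. We show that all admissible finite-range potentials are equivalent.

We use two paths $w_t$ of constant scattering length. On both, $\Omega[w_t]$ is locally Lipschitz in $t$. Let $\varrho_t$ and $f_t$ be a ground state pair density and the scattering solution for $w_t$. Use the minimizers at time $t$ as trial functions at time $\tau$, both in $\Omega$ and in (1.1). For almost every $t$ this gives
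$$\frac d{dt}\Omega[w_t]=\frac{L^3}2\,\partial_\tau\!\int w_\tau\overline{\varrho_t}\,\Big|_{\tau=t},\qquad\partial_\tau\!\int w_\tau f_t^2\,\Big|_{\tau=t}=0 .$$
With $\mathcal R_t$ from Proposition 4.1, it follows that
$$\frac d{dt}\Omega[w_t]=\frac{L^3}2\,\partial_\tau\!\int w_\tau\mathcal R_t\,\Big|_{\tau=t}.\tag{6.1}$$

**Step 1: bounded potentials.** Let $v\le w$ be bounded, admissible and supported in $\overline B_1$. Put $v_t=(1-t)v+tw$ and $a_t=a(v_t)\in[a(v),1]$. The quadratic problem (1.1) is coercive, so $a_t$ is smooth in $t$. The path $w_t=v_t^{(a_t)}$ has scattering length $1$.

For $F\in W^{1,1}_{\rm loc}$, the function
$$t\mapsto\int w_tF=a_t^{-1}\int v_t(y)F(y/a_t)\,dy$$
is $C^1$, with derivative bounded by $C\|F\|_{W^{1,1}(B_{1/a_t})}$. By scaling, Sections 3 and 4 apply to $w_t$ uniformly in $t$, with $v_*=v$. Proposition 3.3 bounds $\varrho_t$ in $W^{1,1}_{\rm loc}$, so $\Omega[w_t]$ is Lipschitz.

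By (6.1) and the first estimate of Proposition 4.1, $|\frac d{dt}\Omega[w_t]|\le C\mu^3L^3$. Thus $v\sim w$.

Any two bounded admissible finite-range potentials can be dilated into $B_1$ and compared with their maximum. Hence they are equivalent.

**Step 2: unbounded potentials.** Dilate $v$ so that it is supported in $B_{1/2}$. Then $a(v)\le\frac12$. By Lemma 5.1, fix $t_0>0$ such that $v_*=\min(v,t_0)$ is admissible. Let $b=1_{\{3/4<|x|<1\}}$.

For $t\ge t_0$ and $\beta\ge0$, the function $a(\min(v,t)+\beta b)$ is locally Lipschitz and nondecreasing in $t$. Its derivative in $\beta$ is $(8\pi)^{-1}\int bf^2$, which is continuous and positive. The function tends to $1$ as $\beta\to\infty$. So there is a unique $\beta(t)\ge0$ such that
$$w_t=\min(v,t)+\beta(t)b$$
has scattering length $a(v)$, and $\beta$ is locally Lipschitz and nonincreasing. Its limit satisfies $a(v+\beta(\infty)b)\le a(v)$, which forces $\beta(\infty)=0$.

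The path is locally Lipschitz in the supremum norm, and $\dot w_t=1_{\{v>t\}}+\dot\beta b$ for almost every $t$. Proposition 4.1 holds uniformly along it, because $w_t\ge v_*$. We have $|\dot w_t|=\dot w_t+2|\dot\beta|b$, and the resolvent identity gives $\frac d{dt}\operatorname{Tr}G_t=-\operatorname{Tr}(G_t\dot w_tG_t)$. By (6.1) and the second estimate of Proposition 4.1,
$$\Big|\frac d{dt}\Omega[w_t]\Big|\le C\mu^3L^3\operatorname{Tr}(G_t|\dot w_t|G_t)\le C\mu^3L^3\Big(-\frac d{dt}\operatorname{Tr}G_t+C|\dot\beta|\Big).$$
The integral of the last bracket over $[t_0,\infty)$ is at most $\operatorname{Tr}G_{t_0}+C\beta(t_0)$.

For fixed $\mu$ and $L$, the minimizing particle numbers are bounded. Monotone convergence of forms, Rellich's theorem and $\beta(t)\to0$ then give $\Omega[w_t]\to\Omega[v]$. Hence $v\sim w_{t_0}$, and Step 1 applies to $w_{t_0}$.

**Step 3: fixed density.** The standard subadditivity argument [13, §3.5] uses only finite range and a lower bound on $H[v]$ linear in $N$. It shows that $e_v$ exists and is convex at small densities, with $e_v(0)=0$. By (2.1), Lemma 2.1 and Dyson's upper bound for hard spheres [1], we have $c\rho^2\le e_v(\rho)\le C\rho^2$. A subgradient $\mu$ of $e_v$ at a small $\rho$ therefore satisfies
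$$0<\mu\le e_v(2\rho)/\rho\le C\rho .$$
Along a sequence $L\to\infty$, the minimizing densities for $\Omega[v]$ converge to some $\rho'\le C\mu$. Along this sequence,
$$e_v(\rho)-\mu\rho\le e_v(\rho')-\mu\rho'\le\liminf\frac{\Omega[v]}{L^3}\le\limsup\frac{\Omega[w]}{L^3}+C\mu^3\le e_w(\rho)-\mu\rho+C\rho^3 .$$
Exchanging $v$ and $w$ completes the proof. ∎

## 7. Proof of Theorem 3

The argument applies whether $e_v$ is defined by a lower or an upper limit.

Since $v\ge c$ near $0$, the proof of Lemma 2.1 applies to $v$, and its conclusion improves to
$$\mathcal E_Q\ge c\,\ell^{-3}n_Q(n_Q-1).$$
Indeed, for $n_Q\ge C\ell^3$ this follows by counting pairs in subcubes of a small fixed size.

Average over translates of a tiling with $\ell=4r$. By subcriticality, for $r\ge1$,
$$V[1_{B_r}]\le Cr^3\big(T+V[|v|]\big)\le Cr^3H[v].$$
Summing over dyadic shells gives $V[|v|1_{\{|x|\ge R\}}]\le CR^{-\varepsilon}H[v]$ for large $R$. With $v_R=v1_{B_R}$, we obtain
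$$(1-CR^{-\varepsilon})H[v]\le H[v_R]\le(1+CR^{-\varepsilon})H[v].$$
In particular $H[v_R]\ge\frac\delta2V[v_-]$ for large $R$, so $v_R$ is subcritical. Moreover $v-v_R\to0$ in $L^1\cap L^{3/2}$, so $a(v_R)\to a(v)$. Thus $v_R$ is admissible for large $R$. Apply Corollary 2 to $v_R$, let $\rho\to0$, and then let $R\to\infty$. ∎
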